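# Dropout Prices Identify Common Values in English Auctions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the symmetric English auction model with interdependent values and conditionally independent signals is nonparametrically identified. Under smoothness, completeness and a relevance condition on observed exit rates, the first four dropout prices from auctions with any fixed number $n\ge5$ of bidders determine the state distribution, the signal distribution and the value function. The model includes the mineral rights model, and the result needs no covariates, ex post values or variation in competition. We also obtain a closed-form measure of the strength of common values from three dropout prices, and a consistent sieve estimator.

## 1 Introduction

Bidders for mineral leases, used cars or foreclosed property are uncertain about the same things, and each knows something the others do not. In an English auction they learn from one another, because every exit is informative. This learning underlies the revenue advantage of the English auction in Milgrom and Weber (1982). To measure that advantage, or to choose a reserve price, an analyst must recover three primitives: the distribution of the common state, the distribution of signals given the state, and the way both enter a bidder's value.

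Whether dropout prices reveal these primitives without parametric assumptions has remained open. For first-price bids and a fixed number of bidders the answer is in general negative, since private values can rationalize the same data (Laffont and Vuong, 1996). For English auctions, Athey and Haile (2002, 2007) point to two further obstacles. First, each dropout price after the first depends on the signals of all bidders who have already left. The prices are therefore an unknown multivariate transformation of the order statistics of signals, which relabeling the signals cannot undo. Second, there is a continuum of symmetric separating equilibria (Bikhchandani, Haile and Riley, 2002). Structural work has accordingly relied on parametric models, following Hong and Shum (2003).

This paper makes three contributions. First, we identify all three primitives. The state may be discrete or continuous, and the value may be a nonseparable function of the state and the bidder's own signal. The analyst need not know which equilibrium is played, provided that dropout prices are smooth functions that treat the revealed signals symmetrically. We know of no earlier nonparametric identification result for English auctions outside private values.

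We start from the idea of Luo, Sang and Xiao (2022). Three consecutive order statistics of conditionally independent variables have a multiplicatively separable density, apart from an indicator that records their ordering. Those authors remove the indicator by confining the three variables to three segments, and then diagonalize an operator. Their method cannot be applied directly here, because the unknown bidding functions destroy separability.

The new step is to undo the bidding functions. What the remaining bidders know depends on which signals have been revealed, and not on the order in which they are listed. The distribution of the next exit is thus a symmetric function of the revealed signals. The data contain only one ordering, but all orderings meet where exits tie. We show that symmetry determines the entire Taylor series of the unknown transformation at such points. Separability is then available again, with Taylor coefficients in place of segments.

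Second, the first-order term of this argument gives an explicit formula for the effect of a rival's signal on a bidder's value. The formula needs only four bidders, and holds without conditional independence or completeness. Common and private values can therefore be told apart in English auctions at a fixed level of competition.

Lastly, we give a consistent sieve minimum distance estimator, and we verify our assumptions for the lognormal model used in applied work.

### Literature Review

Identification results for common values concern sealed bids. They restrict functional forms or the class of information structures (Li, Perrigne and Vuong, 2000; Février, 2008; He, 2015), use ex post values (Hendricks, Pinkse and Porter, 2003), or use bidder-specific covariates (Somaini, 2020; Gimenes and Guerre, 2020). Syrgkanis, Tamer and Ziani (2017) derive bounds. For English auctions, the closest work is Hong and Shum (2003), who estimate the lognormal model of Wilson (1998). They allow asymmetric bidders, which we do not.

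A second literature identifies latent heterogeneity from order statistics. It includes Mbakop (2017), Luo and Xiao (2023), Luo, Sang and Xiao (2022), Cho, Luo and Xiao (2024) and Luo (2026). In those papers each bid depends on the bidder's own draw and the auction's type, so the observed bids are order statistics of conditionally independent variables. That property fails when bidders learn from exits.

Tests for common values usually rely on variation in competition (Athey and Haile, 2002; Haile, Hong and Shum, 2003; Compiani, Haile and Sant'Anna, 2020). Hortaçsu and Kastl (2012) instead use the bid revisions of treasury dealers who observe their customers' bids. Our formula also exploits learning from rivals, but requires no bidder to be observed twice.

Several of our tools are borrowed. Identification by operator diagonalization follows Hu and Schennach (2008), and we implement it with the standard unitary equivalence argument from the moment problem. The map in Lemma 1 is the triangular rearrangement of Rosenblatt (1952) and Knothe (1957). The variational formula in the proof of Theorem 1 is that of Rockafellar and Uryasev (2000).

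Section 2 gives the identification results, Section 3 the estimator and Section 4 the lognormal application. Section 5 concludes. The Supplement contains the proofs.

## 2 Main Identification Results

Consider a button auction with $n$ symmetric risk-neutral bidders and no reserve price. The price rises continuously, exits are public and irreversible, and the last remaining bidder wins at the price of the last exit. The analyst knows $n$ and the distribution of the dropout prices $P_1\le\dots\le P_{n-1}$. Everything may be read conditionally on $n$ and on observed characteristics.

A state $T$ is observed by neither the bidders nor the analyst. Bidder $i$ observes a signal $X_i$.

**Assumption 1 (Conditional Independence).** $T$ has a nondegenerate distribution $\mu$ on $\mathbb R$. Given $T=t$, the signals are i.i.d. with a density $f(x|t)$ that is positive on an open interval $I$, possibly unbounded, and zero elsewhere. Bidder $i$'s value is $U_i=u(T,X_i)$.

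The case $u(t,x)=t$ is the mineral rights model of Wilson (1977). If $u$ does not depend on $t$, values are private. Throughout, $t$ ranges over the support of $\mu$. We write $S(x|t)$ for the survival function, $h=f/S$ for the hazard rate, and $s=\partial_x\log f$.

**Assumption 2 (Smoothness).** $f$ and $u$ are infinitely differentiable in $x$. For every compact $J\subset I$ and every $i\ge0$, the function $\sup_{x\in J}|\partial_x^if(x|t)|$ is bounded in $t$, and $\sup_{x\in J}|\partial_x^iu(t,x)|$ belongs to $L^2(\mu)$.

**Assumption 3 (Monotonicity).** $s(x|t)$ is strictly increasing in $t$, and $u$ is nondecreasing in both arguments. There is no $x$ at which, almost surely, $u(T,x)$ is constant and $\partial_xu(T,x)=0$.

The condition on $s$ is the usual monotone likelihood ratio property. It makes $h(x|t)$ strictly decreasing in $t$.

In a symmetric separating equilibrium, bidders leave in the order of their signals $X_{1:n}\le\dots\le X_{n:n}$, and each exit reveals a signal to the other bidders. Once $x_1,\dots,x_{k-1}$ have been revealed, a bidder with signal $z$ plans to leave at the price $\beta_k(z;x_1,\dots,x_{k-1})$. Hence
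$$P_k=\beta_k(X_{k:n};X_{1:n},\dots,X_{k-1:n}).$$
In the equilibrium of Milgrom and Weber (MW), she bids her expected value on the hypothesis that all remaining bidders share her signal:
$$\beta_k^{MW}(z;x_1,\dots,x_{k-1})=\frac{\int u(t,z)\,f(z|t)^{n-k+1}\prod_{i<k}f(x_i|t)\,\mu(dt)}{\int f(z|t)^{n-k+1}\prod_{i<k}f(x_i|t)\,\mu(dt)}.\tag{1}$$
Other symmetric separating equilibria differ from this one before the last round.

**Assumption 4 (Bidding).** Each $\beta_k$ is given by an infinitely differentiable function on $I^k$ that is symmetric in $(x_1,\dots,x_{k-1})$ and satisfies $\partial_z\beta_k>0$. Moreover, $\beta_{n-1}=\beta^{MW}_{n-1}$.

The MW equilibrium satisfies Assumption 4 under Assumptions 1–3 (Section S.1.1). The assumption also allows unknown shading of the early bids.

We call $(\mu,f,u,\beta)$ a *structure*. Signals have no natural units, so we *normalize* them by $\beta_1(x)=x$. All our assumptions are invariant to smooth relabelings of signals with positive derivative. States have no natural units either, so we index them by their quantiles $t_\tau=\inf\{t:\mu((-\infty,t])\ge\tau\}$, $\tau\in(0,1)$.

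For $\mathbf x=(x_1,\dots,x_k)\in I^k$ and $z\in I$, define
$$Q_k(\mathbf x;z)=\int\prod_{i\le k}f(x_i|t)\;S(z|t)^{n-k}\,\mu(dt).$$
This function is smooth, positive and symmetric in $\mathbf x$, and
$$\partial_zQ_k(\mathbf x;z)=-(n-k)\,Q_{k+1}(\mathbf x,z;z).\tag{2}$$
Let $D_k=\{\mathbf x\in I^k:x_1\le\dots\le x_k\}$. For $(\mathbf x,z)\in D_{k+1}$, the density of the $k$ lowest signals at $\mathbf x$, jointly with the event $X_{k+1:n}>z$, is $\frac{n!}{(n-k)!}Q_k(\mathbf x;z)$. In particular, the three lowest signals have density
$$\frac{n!}{(n-3)!}\,\mathbf 1(x\le y\le z)\int f(x|t)\cdot f(y|t)\cdot f(z|t)S(z|t)^{n-3}\,\mu(dt).\tag{3}$$
This is the separable form used by Luo, Sang and Xiao (2022).

Three issues stand between (3) and the primitives. The signals are not observed, the decomposition must be carried out at ties, and its components must be matched across signal levels. We take them in turn.

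### Unique Signals

We compare two structures, and mark the objects of the second with a tilde. If they fit the same data, they differ by a triangular change of variables.

**Lemma 1.** *Suppose two normalized structures satisfy Assumptions 1–4 and generate the same distribution of $(P_1,\dots,P_K)$, where $K\le n-1$. Then $I=\tilde I$, and there are functions $\Phi_k$ on $D_k$, $k\le K$, each extending smoothly to a neighborhood of every point of $D_k$, with the following properties. Write $\Phi^k=(\Phi_1,\dots,\Phi_k)$ and $J_k=\prod_{j\le k}\partial\Phi_j/\partial x_j$.*

*(a) $\Phi^k$ maps $D_k$ into $D_k$, and $\Phi_k(x,\dots,x)=x$. In particular, $\Phi_1(x)=x$.*

*(b) $\beta_k(x_k;x_1,\dots,x_{k-1})=\tilde\beta_k(\Phi_k;\Phi_1,\dots,\Phi_{k-1})$ on $D_k$.*

*(c) $Q_k(\mathbf x;z)=\tilde Q_k\big(\Phi^k(\mathbf x);\Phi_{k+1}(\mathbf x,z)\big)\,J_k(\mathbf x)$ on $D_{k+1}$, for $k<K$.*

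To restrict $\Phi^k$, we study the next exit. Let $\zeta_k(\mathbf x;q)$ solve $\beta_{k+1}(\zeta_k;\mathbf x)=q$, and set
$$H_k(\mathbf x;q)=Q_k\big(\mathbf x;\zeta_k(\mathbf x;q)\big),\qquad\lambda_k(\mathbf x;q)=-\partial_q\log H_k(\mathbf x;q).$$
Both are smooth on the open set where $\zeta_k$ exists, and both are symmetric in $\mathbf x$. For $\mathbf x\in D_k$ and $\zeta_k>x_k$, $\lambda_k$ is the hazard rate of $P_{k+1}$ at the price $q$, given that the first $k$ exits revealed $\mathbf x$.

**Assumption 5 (Relevance).** For $k=2,3$ and every $x$ in an open dense subset of $I$, there is a price $q$ with $\zeta_k(x,\dots,x;q)>x$ such that $\frac{d}{dx}\lambda_k(x,\dots,x;q)\ne0$.

This is a condition on observables. In the MW equilibrium, tied signals correspond to $P_1=\dots=P_k=x$. The condition then says that the price at which the first bidders leave together affects some later exit rate. It is automatic in two standard settings.

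**Lemma 2.** *Under Assumptions 1–3 and MW bidding, Assumption 5 holds in each of the following cases.*

*(a) Values are private.*

*(b) $I$ is bounded with upper endpoint $\bar x$, $f$ is bounded away from zero, $f$, $\partial_xf$, $u$ and $\partial_xu$ are bounded, and $u(T,\bar x-)$ is not almost surely constant.*

The next lemma is the central step.

**Lemma 3.** *Suppose the conditions of Lemma 1 hold with $K\ge4$, and the first structure satisfies Assumption 5. Then for every $x$ in an open dense subset of $I$ and $k\le3$, the function $\Phi_k(\mathbf x)-x_k$ has zero Taylor series at $(x,\dots,x)$. Consequently, $Q_2$ and $\tilde Q_2$ have the same Taylor series at $(x,x;x)$.*

To see why, let $\pi$ be the leading term of $\Phi_k-x_k$. Symmetry of the exit rate forces $\pi$ to be symmetric. Symmetry of the density, which also involves the Jacobian, forces $\partial\pi/\partial x_k$ to be symmetric. A polynomial with both properties depends only on the sum of its arguments. Since $\pi$ vanishes at ties, it is zero.

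### Unique Decomposition

Fix $x$ and write $a_i=\partial_x^if(x|\cdot)$. Because $Q_2$ is separable, its Taylor coefficients at $(x,x;x)$ include
$$\int a_ia_j\,S^{n-2}\,d\mu\quad\text{and}\quad\int a_ia_j\,h\,S^{n-2}\,d\mu,\qquad i,j\ge0,\tag{4}$$
where $S$ and $h$ are evaluated at $x$. The first array is a Gram matrix. The second represents multiplication by $h$. To diagonalize this operator we need enough variation in the $a_i$.

**Assumption 6 (Local Completeness).** For every $x$ in an open dense subset of $I$, the linear span of $\{\partial_x^if(x|\cdot):i\ge0\}$ is dense in $L^2(\mu)$.

This is the counterpart at a point of the injectivity conditions in Hu and Schennach (2008) and Luo, Sang and Xiao (2022). It does not require analyticity.

**Lemma 4.** *Under Assumptions 1 and 2, Assumption 6 holds in each of the following cases.*

*(a) $\mu$ has finite support, and the densities $f(\cdot|t)$ are linearly independent on every subinterval of $I$.*

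*(b) $f(x|t)=A(x)c(t)e^{t\omega(x)}$, with $A$ and $\omega$ smooth and $\omega'>0$.*

*(c) $x\mapsto f(x|\cdot)$ is real analytic as a map into $L^2(\mu)$, and $\{f(x|\cdot):x\in I\}$ has dense span in $L^2(\mu)$.*

Diagonalization yields the distribution of $h(x|T)$ under the weight $S(x|T)^n$. We record it through the function
$$C(x,a)=\int\big(h(x|t)-a\big)_+\,S(x|t)^n\,\mu(dt),\qquad a\ge0.$$

**Lemma 5.** *Suppose the conditions of Lemma 3 hold and both structures satisfy Assumption 6. Then $C=\tilde C$ on $I\times[0,\infty)$.*

### Unique Ordering and Values

Lemma 5 gives a separate spectrum for each $x$, with weights that change with $x$. We must decide which hazard rates belong to the same state. Monotonicity settles this, because lower states always have higher hazard rates. The weight carried by the lowest $\tau$ fraction of states then solves a differential equation in $x$ whose right side is determined by $C$.

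**Theorem 1.** *Let $n\ge5$. Suppose two normalized structures satisfy Assumptions 1–6 and generate the same distribution of $(P_1,\dots,P_{n-1})$. Then $I=\tilde I$, $\beta_k=\tilde\beta_k$ on $D_k$ for all $k$, and for almost every $\tau\in(0,1)$,*
$$f(x|t_\tau)=\tilde f(x|\tilde t_\tau)\quad\text{and}\quad u(t_\tau,x)=\tilde u(\tilde t_\tau,x)\qquad\text{for all }x\in I.$$
*If both structures use the MW equilibrium, it suffices that they generate the same distribution of $(P_1,\dots,P_4)$.*

The proof, in Section S.1.7, has three steps. First, the differential equation identifies the signal distribution in each state. Second, matching conditional quantiles of signals and prices identifies the bidding functions. Third, we hold a bidder's own signal $z$ fixed and vary a revealed signal. This moves her beliefs about the state without moving $u(\cdot,z)$, and so traces out that function. Sealed bids offer no such variation.

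The theorem identifies the joint law of all values and signals, including the winner's. It therefore determines the symmetric equilibrium revenues of the first-price and second-price auctions, and the effect of a reserve price. Combined with Lemma 2(b), it gives the following.

**Corollary 1.** *Consider mineral rights models with MW bidding and $n\ge5$ that satisfy Assumptions 1–3 and 6. Suppose that $T$, $I$, $f$, $1/f$ and $\partial_xf$ are bounded. Then the first four dropout prices identify the distribution of the common value, and identify the signal distribution given that value up to a relabeling of signals.*

### Common versus Private Values

One feature of the model is identified under much weaker conditions. In this subsection we drop conditional independence. Let the signals be exchangeable, and let $v(x_1;x_2,\dots,x_n)=E[U_1\mid X_1=x_1,\dots,X_n=x_n]$ be symmetric in its last $n-1$ arguments. MW bids are then $\beta_k(z;x_1,\dots,x_{k-1})=v(z;z,\dots,z,x_{k-1},\dots,x_1)$. Define $Q_2(x_1,x_2;z)$ as the density of $(X_1,X_2)$ times the conditional probability that all other signals exceed $z$, and define $\lambda_2$ as before.

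With the normalization $v(x;x,\dots,x)=x$, the quantity
$$B(x)=\frac{\partial v}{\partial x_2}(x;x,\dots,x)$$
is the weight that a bidder places on one rival's signal. It is $0$ under private values and $1/n$ under pure common values. Let $\ell(p_1,p_2;q)$ be the hazard rate of $P_3$ at $q$ given $(P_1,P_2)=(p_1,p_2)$. Its derivatives at $p_1=p_2$ are understood as limits from $p_1<p_2$.

**Theorem 2.** *Let $n\ge4$. Suppose that $v$ and $Q_2$ are smooth, $Q_2>0$, and bidders use MW bids with $\partial_z\beta_k>0$ for $k\le3$. Then for $x<q$ in $I$ with $q\in\beta_3(I;x,x)$,*
$$\partial_{p_1}\ell(x,x;q)=\big(1-2B(x)\big)\,\partial_{p_2}\ell(x,x;q).\tag{5}$$
*If Assumption 5 holds for $k=2$, then $B$ is identified. Under Assumptions 1–3, $B\equiv0$ if and only if $u(T,x)$ is almost surely constant for every $x$.*

Under private values, two nearly tied exits thus have the same marginal effect on the next exit. Under pure common values, the effect of the first is $1-2/n$ times that of the second.

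### The Number of Bidders and Other Limits

Theorem 1 uses three consecutive signals, and decoding the third requires a fourth exit. This explains the condition $n\ge5$. We do not know whether the full model is identified with three or four bidders.

Completeness cannot simply be dropped. Take $f(x|t)=1+t(2x-1)$ on $(0,1)$, with $|t|\le1/2$, $u=1+t$ and MW bidding. Assumptions 1–5 hold, but the distribution of prices depends only on the first $n+1$ moments of $\mu$.

Relevance can fail when signals are unbounded. If $f(x|t)=t^{-1}e^{-x/t}$ and $u=t$, both $Q_k$ and $\beta^{MW}_{k+1}$ depend only on $\sum_ix_i+(n-k)z$, so $\lambda_k$ does not depend on $\mathbf x$. The theorem is silent about this case.

## 3 Sieve Minimum Distance Estimation

The proof of Theorem 1 uses derivatives of all orders at ties, and is not a practical recipe for estimation. Once identification is known, however, an estimator can fit the whole distribution of prices. The support of that distribution depends on the parameters, so we match distribution functions, in the spirit of Bierens and Song (2012).

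Let $n\ge5$, and suppose we observe $(P_1,\dots,P_4)$ in $m$ independent auctions with MW bidding. Write $\theta=(f,u)$ for the primitives as functions of $(\tau,x)$, and let
$$d(\theta,\theta')=\int_0^1\sup_x\big(|f-f'|+|u-u'|\big)\,d\tau .$$

**Assumption 7 (Parameter Space).** The true $\theta_0$ belongs to a $d$-compact set $\Theta$, whose elements come from normalized MW structures that satisfy Assumptions 1–6 with $I=(0,1)$. There is a constant $L$ such that $1/L\le f\le L$ and $|u|\le L$ throughout $\Theta$. The sieves $\Theta_m\subset\Theta$ satisfy $d(\theta_0,\Theta_m)\to0$.

Let $F_\theta$ be the distribution function of $(P_1,\dots,P_4)$ under $\theta$, and let $F_m$ be its empirical counterpart. Let $\hat\theta_m$ minimize $\|F_m-F_\theta\|$ over $\Theta_m$ to within $1/m$, where $\|\cdot\|$ is the $L^2$ norm on $[-L,L]^4$.

**Theorem 3.** *Under Assumption 7, $d(\hat\theta_m,\theta_0)\to0$ almost surely.*

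Given Theorem 1, the argument is the standard one (see Chen, 2007). Compactness is a substantive restriction, and we claim no rate of convergence.

## 4 Application to the Lognormal Model

In the symmetric version of the model of Wilson (1998) and Hong and Shum (2003), $T$ is normal with variance $\sigma_T^2>0$ and $X_i\mid T\sim N(T,\sigma^2)$. The expected value given the state and the bidder's own signal is $u(t,x)=\exp(\alpha t+\gamma x+\delta)$, with $\alpha,\gamma\ge0$ and $\alpha+\gamma>0$. Let $w=\sigma_T^2/(\sigma^2+n\sigma_T^2)$.

**Corollary 2.** *With MW bidding and $n\ge5$, the lognormal model satisfies Assumptions 1–6, and $B=\alpha w/(\gamma+n\alpha w)$.*

No other structure in our class, lognormal or not, therefore generates the same dropout prices, apart from relabelings. The split between common and private components in this model is determined by the data and is not an artifact of normality. The model also has a simple testable implication: the ratio of the two slopes in (5) is the same at all $x$ and $q$ where it is defined.

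## 5 Conclusion

Learning from exits has been regarded as an obstacle to identifying English auctions with common values. We show that it can be undone, because bidders treat revealed signals symmetrically. The separable structure of consecutive order statistics then identifies the information structure, and the learning itself identifies the value function. Asymmetric bidders, auctions with fewer than five bidders, and characteristics seen by bidders but not by the analyst remain open.

## Supplement

## S.1 Identification Proofs

### S.1.1 Preliminary Facts

Assumption 2 justifies all the differentiation under integral signs below. In particular, $Q_k$ and $\beta_k^{MW}$ are smooth.

We use the following covariance inequality. Let $g_1$ be nondecreasing and not almost surely constant, and let $g_2$ be strictly increasing. Then $\mathrm{Cov}(g_1(T),g_2(T))>0$ under any law equivalent to $\mu$ for which the covariance exists. Indeed, twice the covariance equals $E[(g_1(T)-g_1(T'))(g_2(T)-g_2(T'))]$ for an independent copy $T'$.

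Differentiating (1) gives
$$\begin{aligned}\partial_z\beta_k^{MW}&=E[\partial_zu(T,z)]+(n-k+1)\,\mathrm{Cov}\big(u(T,z),s(z|T)\big),\\ \partial_{x_1}\beta_k^{MW}&=\mathrm{Cov}\big(u(T,z),s(x_1|T)\big),\end{aligned}\tag{S1}$$
where moments are taken under the posterior in (1). The first expression is positive by Assumption 3. Symmetry is clear from (1), so MW bidding satisfies Assumption 4.

Finally, $1/h(x|t)=\int_x^{\sup I}\exp\{\int_x^ys(y'|t)\,dy'\}\,dy$ is strictly increasing in $t$.

### S.1.2 Proof of Lemma 1

By the normalization, $P_1=X_{1:n}$. Its survival function $Q_0$ is strictly decreasing exactly on $I$. Hence $I=\tilde I$ and $Q_0=\tilde Q_0$. Put $\Phi_1(x)=x$ and $J_0=1$, so that (c) holds for $k=0$ and (a) and (b) hold for $k=1$.

Suppose $\Phi_1,\dots,\Phi_k$ have been constructed, with $k<K$. Differentiate (c) at level $k-1$ in $z$ and use (2). This gives
$$Q_k(\mathbf x;x_k)=\tilde Q_k\big(\Phi^k(\mathbf x);\Phi_k(\mathbf x)\big)J_k(\mathbf x),\qquad\mathbf x\in D_k,\tag{S2}$$
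and in particular $J_k>0$.

The functions $z\mapsto Q_k(\mathbf x;z)$ and $z'\mapsto\tilde Q_k(\Phi^k(\mathbf x);z')J_k(\mathbf x)$ have negative derivatives and tend to zero at $\sup I$. By (S2), they take the same value at $z=x_k$ and $z'=\Phi_k(\mathbf x)$. So (c) defines a unique increasing bijection $\Phi_{k+1}(\mathbf x,\cdot)$ from $[x_k,\sup I)$ onto $[\Phi_k(\mathbf x),\sup I)$. The implicit function theorem extends it smoothly around every point of $D_{k+1}$. Since $\Phi_{k+1}(\mathbf x,x_k)=\Phi_k(\mathbf x)$, (a) follows.

It remains to prove (b) at level $k+1$. In each structure the map from the $k$ lowest signals to the first $k$ prices is injective. By (b) at lower levels, the prices produced by $\mathbf x$ in the first structure are produced by $\Phi^k(\mathbf x)$ in the second. Let $Z$ have survival function $Q_k(\mathbf x;z)/Q_k(\mathbf x;x_k)$ for $z\ge x_k$. Given these prices, $P_{k+1}$ is distributed as $\beta_{k+1}(Z;\mathbf x)$ in the first structure. By (c) and (S2), it is distributed as $\tilde\beta_{k+1}(\Phi_{k+1}(\mathbf x,Z);\Phi^k(\mathbf x))$ in the second.

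These two conditional laws agree for almost every $\mathbf x\in D_k$. Two continuous, strictly increasing functions of $Z$ with the same law coincide on the support of $Z$. Thus (b) holds for almost every $\mathbf x$ and all $z\ge x_k$, and by continuity on all of $D_{k+1}$. ∎

### S.1.3 Proof of Lemma 2

Fix $x\in I$ and let $\mathbf e=(x,\dots,x)\in I^k$. For $z>x$, let $\kappa(z)$ be $\partial_{x_1}\log H_k(\mathbf e;q)$ evaluated at $q=\beta_{k+1}(z;\mathbf e)$. By symmetry,
$$\frac d{dx}\lambda_k(x,\dots,x;q)=-\frac{k\,\kappa'(z)}{\partial_z\beta_{k+1}(z;\mathbf e)}.$$
So it suffices to show that $\kappa$ is not constant. The chain rule gives
$$\kappa(z)=\partial_{x_1}\log Q_k-\partial_z\log Q_k\,\frac{\partial_{x_1}\beta_{k+1}}{\partial_z\beta_{k+1}}=E_z[s(x|T)]+(n-k)E_z[h(z|T)]\,\frac{\partial_{x_1}\beta_{k+1}}{\partial_z\beta_{k+1}},\tag{S3}$$
where $E_z$ uses the law proportional to $f(x|t)^kS(z|t)^{n-k}\mu(dt)$.

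(a) The second term vanishes. Hence $\kappa'(z)=-(n-k)\,\mathrm{Cov}_z(s(x|T),h(z|T))>0$, because $s$ increases and $h$ decreases strictly in $t$.

(b) The functions $f$ and $u$ are Lipschitz in $x$, so they have limits at $\bar x$, and $s$ is bounded. By (S1), $\partial_z\beta_{k+1}$ is bounded. By (S1), dominated convergence and the covariance inequality, $\partial_{x_1}\beta_{k+1}$ has a positive limit as $z\uparrow\bar x$. Also $h(z|t)\ge(\inf f/\sup f)/(\bar x-z)$. Thus $\kappa(z)\to\infty$. ∎

### S.1.4 Proof of Lemma 3

Take $x$ in the intersection of the two open dense sets in Assumption 5. The claim is trivial for $k=1$. Let $k\in\{2,3\}$, and suppose it holds for all smaller indices. Put $\mathbf e=(x,\dots,x)\in I^k$, and take the price $q$ from Assumption 5.

For $\mathbf x\in D_k$ near $\mathbf e$ and $q'$ near $q$, we have $\zeta_k(\mathbf x;q')>x_k$. Parts (b) and (c) of Lemma 1 then give $H_k(\mathbf x;q')=\tilde H_k(\Phi^k(\mathbf x);q')J_k(\mathbf x)$. Take the logarithmic derivative in $q'$, set $q'=q$, and suppress $q$ and the subscript $k$ on $H$ and $\lambda$:
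$$H(\mathbf x)=\tilde H(\Phi^k(\mathbf x))\,J_k(\mathbf x),\qquad\lambda(\mathbf x)=\tilde\lambda(\Phi^k(\mathbf x)).\tag{S4}$$
The functions $H,\tilde H,\lambda,\tilde\lambda$ are smooth and symmetric on a full neighborhood of $\mathbf e$. The set $D_k$ is the closure in $I^k$ of its interior, so both identities in (S4) hold for Taylor series at $\mathbf e$. All expansions below are identities of such series.

Since $\Phi^k$ fixes the diagonal, $\lambda$ and $\tilde\lambda$ agree on it. By symmetry and Assumption 5,
$$\eta:=\partial_{x_k}\tilde\lambda(\mathbf e)=\frac1k\frac d{dx}\lambda(x,\dots,x)\neq0.$$

Suppose the claim fails for $k$. With $\mathbf y=\mathbf x-\mathbf e$, write
$$\Phi_k(\mathbf x)-x_k=\pi(\mathbf y)+O(|\mathbf y|^{r+1}),$$
where $\pi\neq0$ is a homogeneous polynomial of degree $r$. We have $r\ge1$ because $\Phi_k(\mathbf e)=x$. The other components of $\Phi^k(\mathbf x)-\mathbf x$ have zero Taylor series.

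The second identity in (S4) gives
$$\lambda(\mathbf x)-\tilde\lambda(\mathbf x)=\eta\,\pi(\mathbf y)+O(|\mathbf y|^{r+1}).$$
The left side is symmetric, so $\pi$ is symmetric.

Next, $J_k=1+\partial_k\pi(\mathbf y)+O(|\mathbf y|^r)$ and $\tilde H(\Phi^k(\mathbf x))=\tilde H(\mathbf x)+O(|\mathbf y|^r)$. The first identity in (S4) therefore gives
$$H(\mathbf x)/\tilde H(\mathbf x)=1+\partial_k\pi(\mathbf y)+O(|\mathbf y|^r).$$
The left side is symmetric and $\partial_k\pi$ is homogeneous of degree $r-1$, so $\partial_k\pi$ is symmetric.

Let $\sigma$ exchange coordinates $j$ and $k$. Symmetry of $\pi$ gives $\partial_j\pi(\mathbf y)=(\partial_k\pi)(\sigma\mathbf y)$, and symmetry of $\partial_k\pi$ shows that this equals $\partial_k\pi(\mathbf y)$. All first derivatives of $\pi$ thus coincide, so $\pi=c\,(y_1+\dots+y_k)^r$ for a constant $c$. But $\Phi_k-x_k$ vanishes on the diagonal, so $c=0$. This contradiction proves the first claim.

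The second claim follows by taking Taylor series at $(x,x;x)$ in Lemma 1(c) with $k=2$. ∎

### S.1.5 Proof of Lemma 4

(a) Completeness holds wherever the Wronskian of the densities is nonzero, and this set is open. Suppose the Wronskian vanishes on an interval. Let $r\ge2$ be minimal such that the Wronskian of the first $r$ densities vanishes throughout that interval. On some subinterval the Wronskian of the first $r-1$ has no zero. There, all $r$ densities solve one homogeneous linear differential equation of order $r-1$. They are then linearly dependent, a contradiction.

(b) Here $\partial_x^if$ is $f$ times a polynomial in $t$ of degree exactly $i$. Let $g\in L^2(\mu)$ be orthogonal to all these functions at $x$. The transform $\xi\mapsto\int g(t)c(t)e^{t\xi}\mu(dt)$ converges absolutely on the open interval $\omega(I)$, so it is analytic there. All its derivatives vanish at $\omega(x)$. It therefore vanishes on $\omega(I)$, and $g=0$ by uniqueness of Laplace transforms.

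(c) If $g$ is orthogonal to all derivatives at one point, the analytic function $x\mapsto\int g(t)f(x|t)\mu(dt)$ vanishes on $I$. Hence $g=0$. ∎

### S.1.6 Proof of Lemma 5

Fix $x$ in the open dense set on which Lemma 3 applies and both structures are complete. The two arrays in (4) are $\partial_{x_1}^i\partial_{x_2}^jQ_2$ and $-\frac1{n-2}\partial_z\partial_{x_1}^i\partial_{x_2}^jQ_2$ at $(x,x;x)$. They are therefore the same in both structures.

Define the measure $\rho=(1+h)S^{n-2}\mu$. Its density $S^{n-2}+fS^{n-3}$ with respect to $\mu$ is positive and bounded. The span of the $a_i$ is therefore dense in $L^2(\rho)$. Let $G$ be multiplication by $1/(1+h)$, a bounded self-adjoint operator on $L^2(\rho)$. Then $\langle a_i,a_j\rangle_\rho$ is the sum of the two arrays in (4), and $\langle a_i,Ga_j\rangle_\rho$ is the first array.

Since the Gram matrices agree and both spans are dense, the assignment $a_i\mapsto\tilde a_i$ extends to a unitary operator $W:L^2(\rho)\to L^2(\tilde\rho)$. Since the matrices of $G$ and $\tilde G$ agree, $W^*\tilde GW=G$. Hence
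$$\langle a_0,G^ja_0\rangle_\rho=\langle\tilde a_0,\tilde G^j\tilde a_0\rangle_{\tilde\rho}\qquad\text{for all }j\ge0.$$
These numbers are the moments of the image of the finite measure $f^2\rho$ under $1/(1+h)$. A finite measure on $[0,1]$ is determined by its moments, so the two image measures coincide.

Because $f^2\rho=h^2(1+h)S^n\mu$, the integral $\int\varphi(h)\,h^2(1+h)S^n\,d\mu$ is the same in both structures for every Borel $\varphi\ge0$. Taking $\varphi(h)=(h-a)_+/(h^2(1+h))$ gives $C(x,a)=\tilde C(x,a)$. Finally, $C(x,a)=\int(f-aS)_+S^{n-1}d\mu$ is continuous in $x$, so the equality extends to all of $I$. ∎

### S.1.7 Proof of Theorem 1

Apply Lemma 1 with $K=n-1$, or with $K=4$ in the MW case. Lemma 5 gives $C=\tilde C$.

**Step 1: signals.** Fix $\tau\in(0,1)$ and let $M(x)=\int_0^\tau S(x|t_\nu)^n\,d\nu$. Then $M$ is continuously differentiable, and $M(x)\to\tau$ as $x\downarrow\inf I$. For every $a\ge0$,
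$$-\frac{M'(x)}n=\int_0^\tau hS^n\,d\nu=aM(x)+\int_0^\tau(h-a)S^n\,d\nu\le aM(x)+C(x,a).$$
Equality holds at $a=h(x|t_\tau)$, because $h(x|t_\nu)$ is nonincreasing in $\nu$. Therefore
$$M'(x)=-n\,\Psi(x,M(x)),\qquad\text{where }\Psi(x,y)=\inf_{a\ge0}\{ay+C(x,a)\}.$$
The function $\tilde M$ solves the same equation. Since $\Psi$ is nondecreasing in $y$,
$$\frac d{dx}(M-\tilde M)^2=-2n\,(M-\tilde M)\big(\Psi(x,M)-\Psi(x,\tilde M)\big)\le0.$$
The square tends to zero at $\inf I$, so $M=\tilde M$.

This holds for every $\tau$. Hence for each $x$, $S(x|t_\tau)=\tilde S(x|\tilde t_\tau)$ for almost every $\tau$. Using rational $x$ and continuity, for almost every $\tau$ the equality holds for all $x$. The claim about $f$ follows by differentiation.

**Step 2: bidding functions.** Step 1 implies $Q_k=\tilde Q_k$ for all $k$. By induction in Lemma 1(c), $\Phi_k(\mathbf x)=x_k$ on $D_k$. By Lemma 1(b), $\beta_k=\tilde\beta_k$ on $D_k$ for $k\le K$.

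**Step 3: values.** For $x\le z$, use $\beta_{n-1}(z;x,z,\dots,z)$, or $\beta_2(z;x)$ in the MW case. By (1), either one equals
$$\frac{\int u(t,z)f(z|t)^{n-1}f(x|t)\,\mu(dt)}{\int f(z|t)^{n-1}f(x|t)\,\mu(dt)}.$$
By Steps 1 and 2, both this ratio and its denominator are common to the two structures. Thus, with
$$g(\tau)=\big[u(t_\tau,z)-\tilde u(\tilde t_\tau,z)\big]f(z|t_\tau)^{n-1},$$
we have $\int_0^1g(\tau)f(x|t_\tau)\,d\tau=0$ for all $x\le z$.

Take $z$ at which both structures are complete, and differentiate repeatedly in $x$ from the left at $x=z$. This shows that $g$ is orthogonal to $\mathcal E$, the closed span in $L^2(0,1)$ of the functions $\tau\mapsto\partial_x^if(z|t_\tau)$. By Step 1, the second structure yields the same space $\mathcal E$.

Composition with $\tau\mapsto t_\tau$ is an isometry from $L^2(\mu)$ into $L^2(0,1)$. By Assumptions 2 and 6, it follows that $u(t_\tau,z)f(z|t_\tau)^{n-1}\in\mathcal E$. The same holds for the second structure. So $g\in\mathcal E$, and hence $g=0$.

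Applying this on a countable dense set of $z$ and using continuity proves the claim about $u$. In the MW case, (1) then gives equality of the remaining bidding functions. ∎

### S.1.8 Proof of Theorem 2

By exchangeability, the density of the two lowest signals jointly with $X_{3:n}>z$ is $n(n-1)Q_2$. Hence
$$\lambda_2(x_1,x_2;q)=\ell\big(x_1,\beta_2(x_2;x_1);q\big)$$
for $x_1\le x_2$ near $x$. At $x_1=x_2=x$ we have $\partial_{x_1}\beta_2=B$. Since $\beta_2(x;x)=x$, we also have $\partial_z\beta_2=1-B$.

The function $\lambda_2$ is symmetric, so its two partial derivatives agree at a tie:
$$\partial_{p_1}\ell+B\,\partial_{p_2}\ell=(1-B)\,\partial_{p_2}\ell.$$
This is (5). The derivative in Assumption 5 equals $2(1-B)\partial_{p_2}\ell$. Where it is nonzero, (5) can be solved for $B(x)$, and continuity gives $B$ everywhere.

Under Assumptions 1–3, $B(x)=\mathrm{Cov}(u(T,x),s(x|T))$ given that all signals equal $x$. By the covariance inequality, this is zero exactly when $u(T,x)$ is almost surely constant. ∎

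## S.2 Proof of Theorem 3

On $\Theta$, the denominator in (1) is at least $L^{-n}$. The bidding functions and the joint density of the signals are therefore Lipschitz in $\theta$, from $d$ to the supremum norm. Consequently, $d(\theta_j,\theta)\to0$ implies weak convergence of the laws of prices.

Each such law is absolutely continuous and is supported in $[-L,L]^4$. So $F_{\theta_j}\to F_\theta$ pointwise, and hence in $\|\cdot\|$. The map $\theta\mapsto F_\theta$ is thus continuous. By Theorem 1 it is injective, once parameters at distance zero are identified. As $\Theta$ is compact, its inverse is continuous.

Choose $\theta_m\in\Theta_m$ with $d(\theta_m,\theta_0)\to0$. Then
$$\|F_{\hat\theta_m}-F_{\theta_0}\|\le2\|F_m-F_{\theta_0}\|+\|F_{\theta_m}-F_{\theta_0}\|+1/m.$$
The right side tends to zero almost surely by the Glivenko–Cantelli theorem. ∎

## S.3 Proof of Corollary 2

Assumptions 1–3 are immediate, with $s(x|t)=(t-x)/\sigma^2$. Assumption 4 follows from Section S.1.1, and Assumption 6 from Lemma 4(b).

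Given all $n$ signals, $T$ is normal with fixed variance and with mean $w\sum_ix_i$ plus a constant. Hence
$$\log\beta_{k+1}(z;\mathbf x)=\text{const}+\gamma z+\alpha w\Big((n-k)z+\sum_{i\le k}x_i\Big).$$
So the ratio $R=\partial_{x_1}\beta_{k+1}/\partial_z\beta_{k+1}$ is a nonnegative constant. The formula for $B$ follows by dividing $\partial_{x_1}\beta_2$ at a tie by $\beta_1'$, which accounts for the normalization.

Given $k$ signals, the others are jointly normal with a fixed covariance matrix. Their common mean is $w_k\sum_{i\le k}x_i$ plus a constant, where $w_k=\sigma_T^2/(\sigma^2+k\sigma_T^2)$. Thus $Q_k(\mathbf x;z)=f_k(\mathbf x)\,\bar G_k(z-w_k\sum_ix_i)$, where $f_k$ is the density of $k$ signals and $\bar G_k$ is the survival function of the minimum of a normal vector. By (S3),
$$\kappa(z)=\text{const}-(w_k+R)\,(\log\bar G_k)'(z-kw_kx).$$
If $\kappa$ were constant on $(x,\infty)$, then $\log\bar G_k$ would be affine on a half-line. This is impossible, since $\bar G_k$ is bounded by a normal tail. So Assumption 5 holds. ∎
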